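# A universal Weyl law for Stark resonances

Claude

*Autonomous unpublished manuscript*

**Abstract.** We count the resonances of $-\Delta+Fx_1+V$ on $\mathbb R^d$, $d\ge2$, for bounded compactly supported $V$. In odd dimensions, for every nonzero $V$ of one sign and all $F$ outside a set of Hausdorff dimension zero, the number of resonances of modulus at most $R$ is asymptotic to $C_dF^{-d}R^{3d/2}(\log R)^{1-d}$. The constant and the limiting angular distribution are explicit and independent of $V$. The same law holds generically in every dimension $d\ge2$, and the corresponding integrated upper bound holds without exception. We also prove that every nonzero real potential has infinitely many resonances, and that Korotyaev's one-dimensional counting law holds for all nonzero real potentials.

## 1. Introduction

Let $H=H_0+V$, where $H_0=-\Delta+Fx_1$, $F>0$ and $x=(x_1,y)\in\mathbb R^d$. Unless stated otherwise, a *potential* is a bounded measurable function supported in a ball $\Omega=\{|x|<\rho_0\}$. The operator $G(\lambda)=1_\Omega(H_0-\lambda)^{-1}1_\Omega$ extends from $\operatorname{Im}\lambda>0$ to an entire function.

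The *resonances* are the poles of the continued cut-off resolvent of $H$. Equivalently, they are the points where $1+VG(\lambda)$ is not invertible. We count them with their Gohberg–Sigal multiplicity, that is, as zeros of a Fredholm determinant. Let $N(R)$ be their number in $|\lambda|\le R$, and let $N(R;I)$ count those that also have $\arg\lambda\in I$.

### Previous results

For $d=1$ and $F=1$, Korotyaev proved $N(R)=O(R^{3/2})$ [K1]. In [K2] he proved $N(R)\sim\frac4{3\pi}R^{3/2}$ under a Fourier condition modelled on an endpoint singularity $x^{p-1}$, $\frac12<p<1$.

For $d\ge2$ there are semiclassical results in bounded energy windows: upper bounds by Dimassi and Petkov [DP], and a Weyl law for shape resonances by Kameoka [Ka]. Froese and Herbst [FH] study small fields, mainly for $d=1$. I know of no earlier result giving the growth rate of $N(R)$ for any nonzero real potential when $d\ge2$.

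Without the field, Zworski found the asymptotics in dimension one [Z1]. In higher odd dimensions he proved the sharp upper bound, and asymptotics for a class of radial potentials [Z2]. Generic results are due to Christiansen [C1], Dinh and Vu [DV], Dinh and Nguyên [DN], and Cunningham [Cu]. The generic asymptotics in these papers start from a radial example solved by separation of variables, and their constant depends on the radius of the support. The field destroys this separation of variables.

### New results

Let $d\ge2$. We say that **the Weyl law holds** for $(F,V)$ if, for every interval $I\subset(-\pi,\pi]$,

$$
N(R;I)=\frac{R^{3d/2}}{F^d(\log R)^{d-1}}\left(\frac{2(d-1)}{\pi\,d!}\Big(\frac23\Big)^{d-1}\int_{I\cap(-\frac{2\pi}3,0)}\Big|\sin\frac{3\varphi}2\Big|^{d-2}d\varphi+o(1)\right).\tag{1.1}
$$

In particular,

$$
N(R)\sim C_d\frac{R^{3d/2}}{F^d(\log R)^{d-1}},\qquad C_d=\frac{4}{\sqrt\pi\,d!}\Big(\frac23\Big)^d\frac{\Gamma(\frac{d+1}2)}{\Gamma(\frac d2)},\qquad C_2=\frac49,\quad C_3=\frac{32}{81\pi}.
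$$

For real $V$ we use the following condition.

**(S)** There is a real, compactly supported Lipschitz function $\chi$ such that $|\nabla\chi|^2\le C|V|$ a.e., and $\chi=1$ a.e. on one of the two sets $\{V<0\}$, $\{V>0\}$.

Every potential of one sign satisfies (S), with $\chi=0$. So does every real potential that vanishes outside a bounded domain and has one sign, bounded away from zero, in a layer along the boundary. Such a potential may be arbitrary further inside.

**Theorem 1.** *Let $d\ge2$.*

*(a) If $d$ is odd and $V\ne0$ satisfies (S), then the Weyl law holds for all $F>0$ outside a set of Hausdorff dimension zero.*

*(b) Let $\mathcal V$ be a finite-dimensional real vector space of potentials containing some nonzero $V_*\ge0$. For all $F>0$ outside a set of Hausdorff dimension zero, the Weyl law holds for almost every $V\in\mathcal V$.*

For example, let $V=V_+-V_-$ be any nonzero real potential. By (b), the law holds for $g_+V_+-g_-V_-$ for almost every $(F,g_+,g_-)$.

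**Theorem 2.** *Let $d\ge2$ and $F>0$. Every complex potential satisfies*

$$
\frac{3d}2\int_1^R\frac{N(t)}t\,dt\le(C_d+o(1))\frac{R^{3d/2}}{F^d(\log R)^{d-1}}.\tag{1.2}
$$

*Every nonzero real potential has infinitely many resonances, and*

$$
\int_1^R\frac{N(t)}t\,dt\ge\Big(\frac4{9\pi F}-o(1)\Big)R^{3/2}.\tag{1.3}
$$

**Theorem 3.** *Let $d=1$ and $F>0$, and let $V\in L^2(\mathbb R)$ be real, nonzero and compactly supported. Then $N(R)\sim\frac4{3\pi F}R^{3/2}$. The limiting angular distribution gives mass $\frac12$ to each of the directions $0$ and $-2\pi/3$.*

By Theorem 1, the constant in (1.2) is sharp. I do not know whether the Weyl law holds for *every* $F$ and every nonzero real $V$.

It can fail for complex $V$, by an idea from [C2]. If $d\ge3$ and $V=(x_2+ix_3)1_\Omega$, rotations conjugate $VG$ to $e^{i\theta}VG$. This compact operator therefore has spectrum $\{0\}$, and there are no resonances.

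### Method

The large part of $G$ has size $e^{c|\lambda|^{3/2}}$ and solves the free equation on a polydisc of radius almost $|\lambda|$. Its singular values are therefore graded like harmonic polynomials, with a factor $|\lambda|^{-2}$ per degree. This explains both the logarithm and the universality.

The main difficulty is to exclude cancellation in the Fredholm determinant. We continue the field analytically through the angle $\pi$, where the large part becomes a scalar multiple of a self-adjoint operator. There we prove a sharp lower bound. We then carry that bound back along complex curves on which the upper bound is harmonic.

Complex fields appear in [He, FH]. The use of subharmonicity in auxiliary parameters comes from [C1, DV, DN].

## 2. Preliminaries

In §§2–6, $d\ge2$ and $r$ is a large parameter. Constants are independent of $r$. Put

$$
X=r^{3/2},\qquad \varepsilon=(\log r)^{-1/2},\qquad M=\frac{2X^d}{d!\,(2\log r)^{d-1}}.
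$$

Let $h(\zeta)=\frac43\operatorname{Re}\zeta^{3/2}$ for $|\arg\zeta|\le\pi/3$, and $h(\zeta)=0$ otherwise.

The harmonic polynomials of degree at most $\ell$ form a space of dimension

$$
n_\ell=\binom{\ell+d-1}{d-1}+\binom{\ell+d-2}{d-1}=\frac{2\ell^{d-1}}{(d-1)!}+O\big((1+\ell)^{d-2}\big).
$$

Let $\ell_j=\min\{\ell:n_\ell\ge j\}$. Comparison with an integral shows that, uniformly for $0\le t\le C$ and $\frac12\le q\le3$,

$$
\sum_j\log^+\big(e^{tX}r^{-2q\ell_j}\big)\quad\text{and}\quad\sum_j\log\big(1+e^{tX}r^{-2q\ell_j}\big)\quad\text{both equal}\quad M\big(t^dq^{1-d}+O(\varepsilon)\big).\tag{2.1}
$$

Let $\mathbb P_\rho\subset\mathbb C^d$ be the polydisc of radius $\rho\ge2\rho_0$. Its Hardy space $H^2$ has orthonormal basis $(x/\rho)^\alpha$, and $\|u\|_{H^2}\le\sup|u|$. Write $u_{\ge\ell}$ for the part of the Taylor series of degree at least $\ell$. Cauchy–Schwarz gives

$$
\sup_\Omega|u_{\ge\ell}|\le C(2\rho_0/\rho)^\ell\|u\|_{H^2}.\tag{2.2}
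$$

### Determinant inequalities

For a trace class operator $Y$ with singular values $s_j$, set

$$
\Lambda(Y)=\sum\log(1+s_j),\qquad\nu(Y)=\sum\min(1,s_j).
$$

Both are subadditive [Ro], and $\log|\det(1+Y)|\le\Lambda(Y)$.

**Lemma 2.1.** *If $1+Y$ is invertible, then*

$$
\log|\det(1+Y)|\ge\sum\log^+s_j-3\|(1+Y)^{-1}\|\,\nu(Y).
$$

*Proof.* Let $Y_1=\sum_{j\le n}s_j\langle\cdot,e_j\rangle f_j$ be the part of the singular value expansion with $s_j\ge1$. Let $P$ be the orthogonal projection onto the span $E$ of these $e_j$ and $f_j$. Choose a partial isometry $W$ from $E\ominus\operatorname{span}(e_j)$ onto $E\ominus\operatorname{span}(f_j)$.

Put $Z=W-P-(Y-Y_1)$. Then $\|Z\|_1\le3\nu(Y)$ and $1+Y+Z=(1-P)+Y_1+W$. Hence

$$
\prod_{j\le n}s_j=|\det(1+Y+Z)|\le|\det(1+Y)|\,e^{\|(1+Y)^{-1}Z\|_1}.\qquad\square
$$

### Complex fields

For $s$ on the Riemann surface of the logarithm, define

$$
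p(s;x,x')=(4\pi s)^{-d/2}\exp\Big(\lambda s+\frac{F^2s^3}{12}-\frac{Fs(x_1+x_1')}2-\frac{(x-x')^2}{4s}\Big).
$$

It satisfies $\partial_sp=-(H_0-\lambda)p$ in each space variable. By the Avron–Herbst formula [AH], $p(it)$ is the kernel of $e^{-it(H_0-\lambda)}$. For large $\lambda\in i\mathbb R_+$ we may rotate the contour in $G=\int_0^{i\infty}p\,ds$. This gives the entire continuation

$$
G(\lambda)=\int_0^{e^{i\pi/3}\infty}p\,ds.\tag{2.3}
$$

Introduce complex parameters $\zeta$ and $b\neq0$ by

$$
z=r\zeta,\qquad F=-b^3,\qquad\lambda=-b^2z,\qquad\log a=i\pi-2\log b.
$$

With $s=a\tau$, the exponent of $p$ becomes

$$
z\tau-\frac{\tau^3}{12}-\frac{b\tau(x_1+x_1')}2+\frac{b^2(x-x')^2}{4\tau}.\tag{2.4}
$$

On $L^2(\Omega)$ define

$$
G=A+B,\qquad A=\int_0^{1/r}p\,ds,\qquad B=\int_{1/r}^{a\infty}p\,ds.
$$

The first path has $\arg s=0$, and the second ends along $\arg s=\arg a$. We recover (2.3) at the *physical values*

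$$
b=e^{i\pi/3}F^{1/3},\quad F>0,\qquad\text{where}\quad z=e^{i\pi/3}F^{-2/3}\lambda.\tag{2.5}
$$

For an arbitrary fixed $C_0$, we work in the range

$$
|\zeta|\le C_0,\quad\|V\|_\infty\le C_0,\quad|\arg b|\le\pi,\quad C_0^{-1}\le r^\beta|b|\le C_0,\quad0\le\beta\le1.\tag{2.6}
$$

There $\|A\|\le C/r$, by comparison with the heat kernel. The kernel of $B$ is entire, so $B$ is trace class. Set

$$
D_r(\zeta,b,V)=\det\big(1+(1+VA)^{-1}VB\big),\qquad U_r=M^{-1}\log|D_r|.
$$

The function $D_r$ is holomorphic in $(\zeta,\log b,V)$. The operator in the determinant is $(1+VA)^{-1}(1+VG)$. Hence for physical $b$ the zeros of $D_r$ are the rescaled resonances, with multiplicity.

**For odd $d$, $D_r$ is single-valued in $b$.** Indeed, one turn of $b$ changes $\arg a$ by $4\pi$. Since $p$ changes sign under one turn of $s$, it is $4\pi$-periodic in $\arg s$, and its integral over a doubly traversed circle vanishes.

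## 3. The upper bound

**Proposition 3.1.** *In the range (2.6) we have $\nu(B)\le\varepsilon M$. If also $\|V\|_\infty\le C_0e^{-\sigma X}$ with $\sigma\ge0$, then, uniformly,*

$$
U_r(\zeta,b,V)\le\frac{(h(\zeta)-\sigma)_+^d}{(1+\beta)^{d-1}}+C\varepsilon.\tag{3.1}
$$

*Proof.* Choose $\theta'\in\{0,\pm2\pi/3\}$ with $\operatorname{Re}(\zeta e^{i\theta'})\le0$. Split $B=B_0+K$, where $B_0$ is the integral from $s=1/r$ to $\tau=e^{i\theta'}\infty$.

*The term $B_0$.* Integrate along positive $s$ until $|\tau|=r^{-1/2}$, then along that circle, then along the ray $\arg\tau=\theta'$. By (2.4), the kernel is $O(e^{C\sqrt r})$ on $\Omega\times\Omega$ and $O(e^{Cr})$ on $\mathbb P_{4\rho_0}\times\mathbb P_{4\rho_0}$. Taylor truncation and (2.2) give

$$
s_j(B_0)\le\min\big(e^{C\sqrt r},e^{Cr-cj^{1/d}}\big).
$$

Thus $\nu(B_0)$ and $\Lambda(CB_0)$ are $O(r^{d+1/2})=o(\varepsilon M)$.

*The size of $K$.* We claim that for some $|\theta|<\pi/6$ and all $t\ge0$,

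$$
\operatorname{Re}\Big(\zeta te^{i\theta}-\frac{t^3e^{3i\theta}}{12}\Big)+\varepsilon t\le h(\zeta)+C\varepsilon-\frac{\varepsilon t^3}{12}.\tag{3.2}
$$

Let $\alpha=\arg\zeta\in(-\pi,\pi]$.

- If $|\alpha|\le\pi/3-2\varepsilon$, take $\theta=\alpha/2$. The real part is $k(|\zeta|t-t^3/12)$ with $k=\cos(3\alpha/2)\ge2\varepsilon$. Write $k=(k-2\varepsilon)+2\varepsilon$, and bound the first part using $|\zeta|t-t^3/12\le\frac43|\zeta|^{3/2}$.
- Otherwise take $\theta=\operatorname{sgn}(\alpha)(\pi/6-\varepsilon)$. The real part is then at most $3\varepsilon|\zeta|t-\varepsilon t^3/6$.

This proves (3.2). The same inequality clearly holds with $\theta'$ in place of $\theta$.

For $K$, integrate inwards along $\arg\tau=\theta'$, around $|\tau|=\varepsilon\sqrt r$, and outwards along $\arg\tau=\theta$. Let $\rho=\varepsilon r/|b|$, $x,x'\in\mathbb P_\rho$ and $|\tau|=t\sqrt r$. The last two terms of (2.4) are bounded by $\varepsilon tX$ and $d\varepsilon X$. On the arc the first two terms are $O(\varepsilon X)$. Hence

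$$
|K(x,x')|\le e^{(h(\zeta)+C\varepsilon)X}\quad\text{on }\mathbb P_\rho\times\mathbb P_\rho.\tag{3.3}
$$

*The singular values of $K$.* Let $\mathcal S\subset H^2(\mathbb P_\rho)$ be the closed subspace of solutions of $(H_0-\lambda)u=0$. Let $\mathcal R:\mathcal S\to L^2(\Omega)$ be restriction. The lowest homogeneous Taylor term of a solution is harmonic. So the solutions with no terms of degree below $\ell$ have codimension at most $n_{\ell-1}$ in $\mathcal S$. By (2.2),

$$
s_j(\mathcal R)\le C(2\rho_0/\rho)^{\ell_j}\le Cr^{-(1+\beta-\varepsilon)\ell_j}.
$$

Since $p$ vanishes at both ends of the contour, $K$ solves the equation in each variable. Thus $K=\mathcal R\widehat K\mathcal R^t$, where $\|\widehat K\|$ is bounded by the right side of (3.3). It follows that $\nu(K)=O(X^{d-1})=o(\varepsilon M)$. Horn's inequality also gives

$$
\prod_{j\le n}s_j(K)\le\prod_{j\le n}\big(\|\widehat K\|\,s_j(\mathcal R)^2\big)\qquad\text{for all }n.
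$$

Since $\log(1+e^t)$ is increasing and convex, these inequalities yield [Si, Ch. 1]

$$
\Lambda(2\|V\|_\infty K)\le\sum_j\log\big(1+e^{(h(\zeta)-\sigma+C\varepsilon)X}r^{-2(1+\beta-\varepsilon)\ell_j}\big).
$$

Now use (2.1), subadditivity, and $\|(1+VA)^{-1}\|\le2$. $\square$

For physical $b$ and $\operatorname{Im}\lambda>2\|V\|_\infty$ we have $\|VG\|\le\frac12$. Lemma 2.1 and the bound on $\nu(B)$ then give

$$
U_r\ge-C\varepsilon.\tag{3.4}
$$

**Proof of (1.2).** Take $r=F^{-2/3}R$. Apply Jensen's formula on the circle $|\lambda-\lambda_0|=R$, where $\lambda_0$ is fixed and $\operatorname{Im}\lambda_0>2\|V\|_\infty$. The shift of centre does not affect the leading term, so (3.1) and (3.4) give

$$
\int_1^R\frac{N(t)}t\,dt\le M\Big(\frac1{2\pi}\int_{-\pi}^\pi h(e^{i\alpha})^d\,d\alpha+o(1)\Big).
$$

Evaluating the integral gives (1.2). $\square$

## 4. Singular values for positive $b$ and $\zeta$

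Fix $\zeta>0$, $b_1>0$ and $\beta\in[0,1]$, and put $b=b_1r^{-\beta}$. Let $v\ge0$ be bounded, nonzero and supported in $\Omega$. We write $P\preceq Q$ to mean $P\le e^{C\varepsilon X}Q$.

### 4.1 An Airy representation

For $\eta\in\mathbb R^{d-1}$ put

$$
\psi_\eta(x)=\operatorname{Bi}(z-|\eta|^2-bx_1)\,e^{b\eta\cdot y},\qquad\mathcal K(x,x')=\int_{|\eta|^2\le z}\psi_\eta(x)\psi_{-\eta}(x')\,d\eta.
$$

The kernel $\mathcal K$ is real and symmetric.

**Lemma 4.1.** *In operator norm, both $B$ and $G$ equal $\gamma\mathcal K+O(e^{Cr})$. Here $\gamma=c\,i^{2-d}b^{d-2}$, and $c>0$ depends only on $d$.*

*Proof.* Stone's formula and (2.3), with $d=F=1$ and $\lambda=0$, give the classical identity

$$
\operatorname{Ai}(u)\operatorname{Ai}(u')=\frac1{2\pi i}\int_{e^{-i\pi/3}\infty}^{e^{i\pi/3}\infty}(4\pi s)^{-1/2}e^{s^3/12-s(u+u')/2-(u-u')^2/(4s)}\,ds.
$$

The contour avoids $0$, and both sides are entire in $u,u'$. Multiply $u$ and $u'$ by $e^{2\pi i/3}$, put $s=e^{i\pi/3}\tau$, and use $\operatorname{Ai}(e^{2\pi i/3}u)=\frac12e^{i\pi/3}(\operatorname{Ai}-i\operatorname{Bi})(u)$. This gives

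$$
\int_{e^{-2\pi i/3}\infty}^{+\infty}\tau^{-1/2}e^{\tau(u+u')/2-\tau^3/12+(u-u')^2/(4\tau)}\,d\tau=\pi^{3/2}(\operatorname{Bi}+i\operatorname{Ai})(u)\,(\operatorname{Bi}+i\operatorname{Ai})(u').
$$

Let $I(u,u')$ be the same integral over $[1,\infty)$, for real $u,u'$ with $|u-u'|\le C$. If $u\le C$, then $I=O(e^u)$. If $-C\le u\le Cr$, then

$$
I(u,u')=\pi^{3/2}\operatorname{Bi}(u)\operatorname{Bi}(u')+O(e^{Cr}).
$$

Indeed, the remaining contour can be taken to be a ray and an arc of $|\tau|=1$, which contribute $O(e^{Cr})$. The products containing $\operatorname{Ai}$ are $O(e^{C\sqrt r})$.

In $B$, the part of the path with $|\tau|\le1$ contributes $O(e^{Cr})$. On $\tau\ge1$ insert

$$
e^{b^2|y-y'|^2/(4\tau)}=(\tau/\pi)^{(d-1)/2}\int e^{-\tau|\eta|^2+b\eta\cdot(y-y')}\,d\eta.
$$

That part becomes a positive constant times

$$
a^{1-d/2}\int e^{b\eta\cdot(y-y')}\,I(z-|\eta|^2-bx_1,\;z-|\eta|^2-bx_1')\,d\eta,
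$$

and $a^{1-d/2}=i^{2-d}b^{d-2}$. The two estimates on $I$ finish the proof. $\square$

### 4.2 A polynomial inequality

Let $L=\lceil C_1X/\log r\rceil$, with $C_1$ fixed. Write $\|P\|$ for the Euclidean norm of the coefficients of a polynomial $P$. We use the following consequence of the Remez inequality of Brudnyi and Ganzburg [BG]. If $E$ is a subset of positive measure of a fixed ball, $n\geq1$ and $\deg P\le n$, then

$$
\|P\|\le(C/|E|)^{2n}\|P\|_{L^2(E)}.\tag{4.1}
$$

Note that $\varepsilon^{-CL}\preceq1$. For $\omega\in\mathbb R^{d-1}$ with $|\omega|\le\varepsilon$, define

$$
\mu(\omega)=z^{-1/2}\frac{\operatorname{Bi}'}{\operatorname{Bi}}\big(z(1-|\omega|^2)\big).
$$

This function is bounded uniformly in $r$.

**Lemma 4.2.** *For real polynomials $P,Q$ in $\omega$ of degree at most $L$,*

$$
\|P\|+\|Q\|\preceq\|P+\mu Q\|_{L^2(|\omega|\le\varepsilon)}.
$$

*Proof.* We eliminate $\mu$ by a Wronskian, as in Siegel's method in transcendence theory. Normalize $\|P\|+\|Q\|=1$. Put $f=P+\mu Q$, $\partial=\partial_{\omega_1}$ and $\hbar=z^{-3/2}$. The Airy equation gives $\hbar\,\partial\mu=-2\omega_1(1-|\omega|^2-\mu^2)$. Therefore

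$$
\begin{aligned}
\Theta&:=2\omega_1\big(P^2+(|\omega|^2-1)Q^2\big)+\hbar(Q\partial P-P\partial Q)\\
&\;=2\omega_1f\,(P-\mu Q)+\hbar(Q\partial f-f\partial Q).
\end{aligned}\tag{4.2}
$$

The first line defines a polynomial on all of $\mathbb R^{d-1}$, and we bound it from below on the cube $[2,3]^{d-1}$. On almost every line parallel to the $\omega_1$-axis,

$$
\frac{Q\partial P-P\partial Q}{P^2+Q^2}=\sum_k\operatorname{Im}\frac1{\omega_1-\xi_k},
$$

where $\xi_k$ are the complex roots of $Q+iP$. The $L^1$ norm of this function on the line is at most $\pi L$. So its modulus is at most $2\pi L$ on at least half of the cube. Since $\hbar L\to0$, on that half

$$
\Theta\ge(4-2\pi\hbar L)(P^2+Q^2)\ge P^2+Q^2.
$$

By (4.1), $1\preceq\|\Theta\|$.

Let $\varrho=(\varepsilon^2-|\omega|^2)_+$. Applying (4.1) on $|\omega|\le\varepsilon/2$ gives $1\preceq\int\varrho\,\Theta^2$. Substitute the second line of (4.2) for one factor $\Theta$, and integrate the term containing $\partial f$ by parts. All the other factors are $O(e^{CL})$, so $\int\varrho\,\Theta^2\preceq\|f\|_{L^2(|\omega|\le\varepsilon)}$. $\square$

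### 4.3 The lower bound

On $\mathbb P_r$ we have $|\psi_\eta|\le e^{CX}$ for $|\eta|^2\le z$. Let $\sum_{|\alpha|\le L}c_\alpha(\eta)x^\alpha$ be the Taylor polynomial of $\psi_\eta$. By (2.2), we can fix $C_1\ge h(\zeta)$ so large that this truncation changes $\psi_\eta$ and $\mathcal K$ by $O(1)$ on $\Omega$. Define

$$
\Gamma=\int_{|\eta|^2\le z}c(\eta)c(\eta)^t\,d\eta\ge0,\qquad\mathcal D=\operatorname{diag}\big((-1)^{|\alpha|-\alpha_1}\big),\qquad Wq=v\sum_{|\alpha|\le L}q_\alpha x^\alpha.
$$

Since $c(-\eta)=\mathcal Dc(\eta)$, the matrices $\Gamma$ and $\mathcal D$ commute, and

$$
v\mathcal Kv=W\Gamma\mathcal DW^*+O(1).\tag{4.3}
$$

We have $\|W\|\le e^{CL}$. Applying (4.1) on a set where $v$ is bounded below shows that $W$ has a left inverse of norm at most $e^{CL}$.

**Proposition 4.3.** *For fixed $0\le\sigma<h(\zeta)$,*

$$
\sum_j\log^+\big(\tfrac12e^{-\sigma X}s_j(vBv)\big)\ge M\Big(\frac{(h(\zeta)-\sigma)^d}{(1+\beta)^{d-1}}-C\varepsilon\Big).
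$$

*Proof.* Let $\ell\le L$. Exactly $n_\ell$ indices $\alpha=(\alpha_1,\alpha')$ satisfy $\alpha_1\le1$ and $|\alpha|\le\ell$. For these indices and $|\omega|\le\varepsilon$,

$$
c_\alpha(\sqrt z\,\omega)=\operatorname{Bi}\big(z(1-|\omega|^2)\big)\,(-\mu)^{\alpha_1}\omega^{\alpha'}\,\frac{(b\sqrt z)^{|\alpha|}}{\alpha!}.
$$

The square of the first factor is at least $e^{(h(\zeta)-C\varepsilon)X}$. The last factor is at least $(b\sqrt z/L)^{|\alpha|}\ge r^{-(1+\beta)\ell}$. For a real vector $q$ supported on these indices, restrict the integral defining $\Gamma$ to $|\omega|\le\varepsilon$. Lemma 4.2 gives

$$
\langle\Gamma q,q\rangle\ge e^{(h(\zeta)-C\varepsilon)X}r^{-2(1+\beta)\ell}|q|^2.
$$

By the min–max principle, (4.3) and Lemma 4.1,

$$
s_j(vBv)\ge e^{(h(\zeta)-C\varepsilon)X}r^{-2(1+\beta)\ell_j}-e^{Cr}.
$$

For $\ell_j>L$ this holds trivially, because the right side is negative. Since $r=o(\varepsilon X)$, the proposition follows from (2.1). $\square$

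**Lemma 4.4.** *Let $\beta=\frac12$, so that $\kappa=b\sqrt z$ is constant. Suppose that, along a sequence $r\to\infty$, we have $\phi_r\rightharpoonup\phi$ in $L^2$ and $vGv\phi_r$ is bounded. Then*

$$
\int v\phi\,e^{\kappa\theta\cdot x}\,dx=0\qquad\text{for all }\theta\in\mathbb S^{d-1}.
$$

*Proof.* Put $q=W^*\phi_r$. By Lemma 4.1 and (4.3), both $|q|$ and $|\Gamma q|=|\Gamma\mathcal Dq|$ are $\preceq1$. Hence $\langle\Gamma q,q\rangle\preceq1$, and so

$$
\int_{|\eta|^2\le z}\Big|\int v\phi_r\psi_\eta\,dx\Big|^2d\eta\preceq1.
$$

Let $\eta=\sqrt z\,\omega$ with $|\omega|\le\frac12$. Then $\operatorname{Bi}(z-|\eta|^2)\ge e^{cX}$. Also, uniformly in $\omega$ and $x\in\Omega$,

$$
\frac{\psi_\eta(x)}{\operatorname{Bi}(z-|\eta|^2)}\longrightarrow e^{\kappa\theta\cdot x},\qquad\theta=\big(-\sqrt{1-|\omega|^2},\,\omega\big).
$$

The conclusion follows on a spherical cap. It extends to the connected sphere by analyticity. $\square$

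## 5. Absence of cancellation

**Proposition 5.1.** *Fix $\zeta>0$ and a real potential $V\ne0$.*

*(a) Suppose $d$ is odd and $V$ satisfies (S). For every sufficiently large fixed $\kappa$,*

$$
U_r(\zeta,\kappa z^{-1/2},V)\ge(3/2)^{1-d}h(\zeta)^d-C\varepsilon.
$$

*(b) Suppose $V\ge0$. For fixed $0<\sigma<h(\zeta)$,*

$$
U_r(\zeta,1,i^{d+1}e^{-\sigma X}V)\ge(h(\zeta)-\sigma)^d-C\varepsilon.
$$

*Proof.* Work on $L^2(\{V\ne0\})$, with $v=|V|^{1/2}$ and $J=\operatorname{sgn}V$. For $|g|\le1$ we have $D_r(\zeta,b,gV)=\det(1+Y)$, where

$$
Y=g(J+gvAv)^{-1}vBv,\qquad1+Y=(J+gvAv)^{-1}(J+gvGv).
$$

Here $s_j(Y)\ge\frac12|g|s_j(vBv)$ and $\nu(Y)\le C\varepsilon M$. By Lemma 2.1 and Proposition 4.3, it suffices to prove

$$
\|(J+gvGv)^{-1}\|\le C.\tag{5.1}
$$

*(b)* Here $J=1$ and $g\gamma$ is purely imaginary. By Lemma 4.1, $gvGv$ is skew-adjoint up to an error $O(e^{Cr-\sigma X})$. This gives (5.1).

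*(a)* Here $g=1$, $\lambda=-\kappa^2$ and $F=-b^3\to0$. Write the kernel as $G=G'+iG''$, with $G'$ and $G''$ real and symmetric.

Take the path of integration from $0$ to $1$, around the unit circle to $e^{i\pi}$, and out along $\arg s=\pi$. Because $d$ is odd, $p\,ds$ is purely imaginary on this last ray. Hence, in operator norm on $L^2(\Omega)$,

$$
G'\longrightarrow R_\kappa+S,\qquad R_\kappa=(-\Delta+\kappa^2)^{-1},\qquad S=\operatorname{Re}\int_{+\infty}^{e^{i\pi}}p|_{F=0}\,ds.
$$

The kernel $S$ is a smooth radial function of $x-x'$. It satisfies $(-\Delta+\kappa^2)S=-\operatorname{Re}p(e^{i\pi})|_{F=0}=0$. Therefore it is a multiple of $\int_{\mathbb S^{d-1}}e^{\kappa\theta\cdot(x-x')}d\theta$.

The kernel $G''=\operatorname{Im}B$ is smooth on $\mathbb R^d\times\mathbb R^d$ and satisfies $(H_0-\lambda)G''=\operatorname{Im}p(1/r)=0$.

Suppose (5.1) fails. The operator is Fredholm of index zero, so there are unit vectors $\phi_r$ with $(J+vGv)\phi_r\to0$ along a sequence. We may assume that they converge weakly. Lemma 4.4 and the compactness of $S$ give $Sv\phi_r\to0$. Setting $u_r=G''v\phi_r$, a function on $\mathbb R^d$, we obtain

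$$
J\phi_r+vR_\kappa v\phi_r+ivu_r\longrightarrow0.\tag{5.2}
$$

In the rest of the proof, constants are independent of $\kappa\ge1$. Since $\|vR_\kappa v\|\le C\kappa^{-2}$, we have $\|vu_r\|\le C$ for large $r$. Multiply $(-\Delta+\kappa^2+Fx_1)u_r=0$ by $\chi^2\overline{u_r}$, with $\chi$ from (S), and take real parts:

$$
\int|\nabla(\chi u_r)|^2+\int(\kappa^2+Fx_1)|\chi u_r|^2=\int|\nabla\chi|^2|u_r|^2\le C\|vu_r\|^2.
$$

Thus $\|\chi u_r\|\le C/\kappa$ for large $r$, and (5.2) gives $\|\chi\phi_r\|\le C/\kappa+o(1)$. The function $J$ is a.e. constant outside $\{\chi=1\}$, so

$$
|\langle J\phi_r,\phi_r\rangle|\ge1-C\kappa^{-2}-o(1).
$$

On the other hand, $\langle vu_r,\phi_r\rangle$ is real. Pairing (5.2) with $\phi_r$ and taking real parts gives

$$
|\langle J\phi_r,\phi_r\rangle|\le C\kappa^{-2}+o(1).
$$

For large $\kappa$ these two bounds contradict each other. $\square$

## 6. Proof of Theorem 1

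### Step 1: moving to complex $\zeta$

Fix $\zeta_0\ne0$ with $|\arg\zeta_0|<\pi/3$. Put $w_0=\frac43\zeta_0^{3/2}$, $h_0=\operatorname{Re}w_0=h(\zeta_0)$, $w_1=\frac32h_0$ and $\zeta(w)=(3w/4)^{2/3}$. Consider the rectangle

$$
h_0\le\operatorname{Re}w\le2h_0,\qquad|\operatorname{Im}w|\le|\operatorname{Im}w_0|+1.
$$

On it define a subharmonic function, in cases (a) and (b) respectively, by

$$
\begin{aligned}
u(w)&=U_r\big(\zeta(w),\,b_1r^{1-w/h_0},\,V\big)-h_0^{d-1}\operatorname{Re}w,\qquad b_1=\kappa\,\zeta(w_1)^{-1/2},\\
u(w)&=U_r\big(\zeta(w),\,1,\,i^{d+1}e^{-(w-h_0)X}V_*\big)-h_0^d.
\end{aligned}
$$

In the first case we use that $D_r$ is single-valued in $b$. Apply Proposition 3.1 with $1+\beta=\operatorname{Re}w/h_0$ and $\sigma=0$ in the first case, and with $\beta=0$ and $\sigma=\operatorname{Re}w-h_0$ in the second. It gives $u\le C\varepsilon$ on the rectangle. Proposition 5.1 gives $u(w_1)\ge-C\varepsilon$.

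The boundary segment $w_0+i[-\sqrt\varepsilon,\sqrt\varepsilon]$ has harmonic measure at least $c\sqrt\varepsilon$ from $w_1$. By the two-constants theorem, $u\ge-C\sqrt\varepsilon$ at some point of this segment.

Now take $r=r_n=2^n$. We have found points $\zeta_n\to\zeta_0$ with $h(\zeta_n)=h_0$ such that, in the respective cases,

$$
\max_{|b|=b_1}U_{r_n}(\zeta_n,b,V)\ge h_0^d-Cn^{-1/4},\qquad\max_{|g|=1}U_{r_n}(\zeta_n,1,gV_*)\ge h_0^d-Cn^{-1/4}.\tag{6.1}
$$

### Step 2: moving to physical parameters

**Lemma 6.1.** *Let $O\subset\mathbb C$ be a domain, $Q\subset O$ compact, and $\vartheta>0$. Suppose that on each relatively compact subdomain, for large $n$, the function $u_n$ is subharmonic and at most $Cn^{-\vartheta}$. Suppose also that $\max_Qu_n\ge-Cn^{-\vartheta}$. Then, for every $\xi\in O$ outside a set of Hausdorff dimension zero, $u_n(\xi)\ge-n^{-\vartheta/2}$ for all large $n$.*

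*Proof.* The exceptional set is Borel. Suppose it has positive dimension. By Frostman's lemma, it carries a compactly supported probability measure $m$ that gives mass at most $Ct^\delta$ to discs of radius $t$, for some $\delta>0$.

Take a relatively compact subdomain containing $Q$ and $\operatorname{supp}m$. On it the functions $\tilde u_n=n^\vartheta u_n-C$ are nonpositive, and their maxima on $Q$ are bounded below. They therefore form a relatively compact family in $L^1_{\rm loc}$. The Riesz decomposition gives

$$
\tilde u_n(\xi)\ge\int\log|\xi-\xi'|\,dm_n(\xi')-C\quad\text{on }\operatorname{supp}m,
$$

where the positive measures $m_n$ have uniformly bounded masses and supports. By Jensen's inequality, $\int e^{-c\tilde u_n}dm\le C$ for small $c>0$. Hence

$$
m\{u_n<-n^{-\vartheta/2}\}\le Ce^{-cn^{\vartheta/2}}.
$$

By the Borel–Cantelli lemma the exceptional set is $m$-null, a contradiction. $\square$

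In case (a), apply the lemma to $b\mapsto U_{r_n}(\zeta_n,b,V)-h_0^d$ on $\mathbb C\setminus\{0\}$. The hypotheses follow from (3.1) and (6.1). Restrict to the ray (2.5). For all $F$ outside a set of dimension zero, we obtain

$$
U_{r_n}(\zeta_n,b,V)\longrightarrow h(\zeta_0)^d.\tag{6.2}
$$

In case (b), let $g^{(n)}$ attain the maximum in (6.1). Apply the lemma to $b\mapsto U_{r_n}(\zeta_n,b,g^{(n)}V_*)-h_0^d$ on $\operatorname{Re}b>0$, and fix a nonexceptional physical $b$. Write $V=\sum g_kV_k$ in a basis of $\mathcal V$ with $V_1=V_*$.

Next apply the lemma in $g_1$, with $Q$ the unit circle and the other coordinates zero. Fix a nonexceptional $g_1$ and apply it in $g_2$, with $Q=\{0\}$. Continue through the coordinates; each step halves $\vartheta$. By Fubini's theorem, (6.2) holds for almost every $V\in\mathcal V$.

Taking countable unions of exceptional sets, we may assume that (6.2) holds for a dense set of points $\zeta_0$ in the sector.

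### Step 3: the limiting distribution

Fix such a pair $(F,V)$. By (3.1) and (3.4), the functions $U_{r_n}(\cdot,b,V)$ form a relatively compact family in $L^1_{\rm loc}(\mathbb C)$. If a subsequence converges to a subharmonic function $U$, then along it $\limsup U_{r_n}(\xi_n)\le U(\xi)$ whenever $\xi_n\to\xi$ [Hö, Theorem 4.1.9].

By (3.1), $U\le h^d$. By (6.2), equality holds on a dense subset of the sector $|\arg\zeta|<\pi/3$. Upper semicontinuity extends the equality to the whole sector. Outside the closed sector, $U\le0$, and $U$ attains the value $0$ there by (3.4). The maximum principle gives $U=0$ there.

Thus the whole sequence converges to $h^d$. Taking Laplacians,

$$
\frac1{M(r_n)}\sum_{D_{r_n}(\zeta)=0}\delta_\zeta\;\longrightarrow\;\frac1{2\pi}\Delta(h^d)=\frac{2d(d-1)}\pi\,|\zeta|\,h(\zeta)^{d-2}\,1_{\{|\arg\zeta|<\pi/3\}}\,d^2\zeta.
$$

There is no mass on the boundary rays, because $h^d$ is $C^1$. For an interval $I'\subset(-\frac\pi3,\frac\pi3)$, the limit measure of $\{|\zeta|\le t,\ \arg\zeta\in I'\}$ is

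$$
t^{3d/2}\,\frac{d-1}\pi\Big(\frac43\Big)^{d-1}\int_{I'}\cos^{d-2}\frac{3\alpha}2\,d\alpha.
$$

The counting functions are monotone in $t$, so they converge uniformly for $1\le t\le2$. Write $F^{-2/3}R=tr_n$ and $\alpha=\varphi+\pi/3$, as in (2.5). This gives (1.1). $\square$

## 7. Arbitrary real potentials

It remains to prove (1.3) and Theorem 3. By scaling we may take $F=1$. For $\operatorname{Im}\lambda<0$ let $w(\lambda)=-\frac43(-\lambda)^{3/2}$. Then

$$
\operatorname{Re}w=-\tfrac43|\lambda|^{3/2}\sin\big(\tfrac32\arg\lambda\big),
$$

which is negative exactly when $-\pi<\arg\lambda<-2\pi/3$. We need one standard fact.

**(Z)** *If $q\not\equiv0$ is holomorphic and $O(e^{C|\lambda|^{1/2}})$ in a sector of opening $\theta_0\in(2\pi/3,\pi]$, then $r^{-3/2}\log|q(r\,\cdot)|\to0$ locally in measure.*

To see this, multiply $q$ by the exponential of a suitable square root to make it bounded, and map the sector to a half-plane. The canonical factorization of bounded functions then gives $\log|q(r\,\cdot)|=O(r^{\pi/\theta_0})$ in $L^1_{\rm loc}$, and $\pi/\theta_0<3/2$.

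Put $G_-(\lambda)=G(\bar\lambda)^*$ and $T=(1+VG_-)^{-1}V$. For $\operatorname{Im}\lambda<0$ we have $T=V-V(H-\lambda)^{-1}V$. Stone's formula gives $G-G_-=2\pi iE$, where

$$
E(x,x')=(2\pi)^{1-d}\int\Phi_\eta(x)\Phi_{-\eta}(x')\,d\eta,\qquad\Phi_\eta(x)=\operatorname{Ai}(x_1+\eta^2-\lambda)\,e^{i\eta\cdot y}.
$$

Define the meromorphic function $f(\lambda)=\det(1+2\pi iTE)$.

### Proof of Theorem 3

For real compactly supported $V\in L^2$, we use the following results of [K1], with $D=\det(1+|V|^{1/2}G|V|^{1/2}\operatorname{sgn}V)$.

- The function $D$ is entire and $O(e^{C|\lambda|^{3/2}})$.
- In $\operatorname{Im}\lambda\ge0$, it has no zeros and tends to $1$ at infinity.
- The operator $|V|^{1/2}(H-\lambda)^{-1}|V|^{1/2}$ is uniformly bounded off the real axis.
- The resonances determine $V$.

Here $f=D(\lambda)/\overline{D(\bar\lambda)}=1+2\pi i\int\Phi\,T\Phi$, with $\Phi=\operatorname{Ai}(\cdot-\lambda)$. If $f\equiv1$, there are no resonances, so $V=0$. Hence $q=e^{-w}(f-1)$ is not identically zero. By the Airy asymptotics, $q=O(e^{C|\lambda|^{1/2}})$ in the lower half-plane.

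By (Z), $r^{-3/2}\log|D(r\,\cdot)|$ converges locally in measure to $(\operatorname{Re}w)_+$ in the lower half-plane. It converges to $0$ in the upper half-plane. These functions are subharmonic and locally uniformly bounded above, so the convergence holds in $L^1_{\rm loc}(\mathbb C)$.

The Riesz measure of the limit lies on the rays $\arg\lambda=0$ and $\arg\lambda=-2\pi/3$. On each ray it has density $\frac1{2\pi}|w'|=\frac1\pi|\lambda|^{1/2}$. Each ray therefore contributes $\frac2{3\pi}R^{3/2}$. $\square$

### Proof of (1.3)

Let $d\ge2$, and regard $D_r$ as a function of $\lambda$. Then $f(\lambda)=D_r(\lambda)/\overline{D_r(\bar\lambda)}$ for $|\lambda|\le2r$. So the zeros of $f$ are resonances, and its poles are conjugates of resonances. By (3.1) and (3.4), $f$ has finite order.

Consider the sector $\Sigma=-i+\{-\pi<\arg\lambda<-\pi/6\}$. In it $T$ is bounded, and $\operatorname{Re}(\eta^2-\lambda)^{3/2}\ge\operatorname{Re}(-\lambda)^{3/2}+c|\eta|^3$ for real $\eta$. The Airy asymptotics give

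$$
\|TE\|_1\le e^{\operatorname{Re}w+C|\lambda|^{1/2}},\qquad\lambda\in\Sigma.\tag{7.1}
$$

*The function $f$ is not constant.* Suppose it is. Then $f\equiv1$ by (7.1). Put $q_m=e^{-mw}\operatorname{tr}(TE)^m$. Far out in closed subsectors of $\{\operatorname{Re}w<0\}$, expanding $\log f$ gives

$$
\sum_{m\ge1}\frac{(-2\pi i)^m}m\,e^{mw}q_m=0.
$$

The first $q_m$ that is not identically zero would be $O(e^{-c|\lambda|^{3/2}})$ there, contrary to (Z). Hence all $q_m$ vanish.

For real $\lambda$ outside a discrete set, $E\ge0$ and $T-T^*=2\pi iTET^*=2\pi iT^*ET$. Thus $1+2\pi iE^{1/2}TE^{1/2}$ is unitary. So $E^{1/2}TE^{1/2}$ is normal. All its powers have trace zero, so it vanishes. By analytic continuation,

$$
\int\Phi_{\eta'}\,T\Phi_\eta\,dx=0\qquad(\eta,\eta'\in\mathbb C^{d-1},\ \operatorname{Im}\lambda<0).\tag{7.2}
$$

Fix $\xi=(\xi_1,\xi')\in\mathbb R^d$ with $\xi_1<0$ and $\xi'\ne0$. For $t\to+\infty$, put $k=\xi_1+i/t$ and

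$$
\Xi_\pm=(P_\pm,\eta_\pm)=(k,\xi')\pm t\big(-|\xi'|,\;k\xi'/|\xi'|\big),\qquad\lambda=(1+t^2)(k^2+|\xi'|^2).
$$

Then $\Xi_\pm^2=\lambda$ and $\operatorname{Im}\lambda\to-\infty$, so $T\to V$ in norm. Also $\operatorname{Im}\Xi_\pm$ is bounded, $\operatorname{Im}P_\pm>0$, and $\operatorname{Im}P_\pm^3\to+\infty$. The Airy asymptotics give

$$
\Phi_{\eta_\pm}(x)/\operatorname{Ai}(-P_\pm^2)=e^{i\Xi_\pm\cdot x}+o(1)\quad\text{on }\Omega.
$$

Since $\Xi_++\Xi_-\to2\xi$, (7.2) implies $\int Ve^{2i\xi\cdot x}dx=0$. This holds on an open set of $\xi$, so $V=0$, a contradiction.

*Counting.* By (7.1) and Cauchy's estimate,

$$
\log|f/f'|\ge-\operatorname{Re}w-o(|\lambda|^{3/2})
$$

on closed subsectors of $-\pi<\arg\lambda<-2\pi/3$. Since $\overline{f(\bar\lambda)}=1/f(\lambda)$, the reflected bound holds in the conjugate sector. The Nevanlinna proximity function therefore satisfies

$$
m(R,f/f')\ge\Big(\frac8{9\pi}-o(1)\Big)R^{3/2}.
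$$

Since $f$ has finite order, the lemma on the logarithmic derivative gives $m(R,f'/f)=O(\log R)$ [Ha]. The poles of $f'/f$ are simple, and they lie among the resonances and their conjugates. Nevanlinna's first main theorem now gives

$$
m(R,f/f')\le2\int_1^R\frac{N(t)}t\,dt+O(\log R).
$$

This proves (1.3) and completes the proof of Theorem 2. $\square$
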